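\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{exa}{Example}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\gs}{\gamma^{\star}}
\newcommand{\hg}{\widehat\gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[The MLE of a monotone single index]{The maximum likelihood estimator of a monotone single index converges at rate $n^{-4/9}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We observe $n$ i.i.d.\ pairs $(W_i,Y_i)$. Given $W_i$, the response $Y_i$ is drawn from a one-parameter exponential family, at a parameter which is an unknown increasing function of an index $\ip{\gs}{W_i}$. We study the estimator of the direction $\gs$ that maximizes the likelihood over all directions and all nondecreasing links. For binary responses this is Cosslett's estimator, which is also the maximum likelihood estimator in current status linear regression. For Gaussian responses it is the least squares estimator of the monotone single index model. Its error is known to be at most of order $n^{-1/3}$, and whether it is of order $n^{-1/2}$ is a long-standing question. We answer it in the negative. For every exponential family, under regularity assumptions on the link and on the design, the error is bounded from above and from below by $n^{-4/9}$, up to logarithmic factors, with a probability tending to one. The profile log-likelihood ratio diverges like $n^{1/9}$. The proof writes the profile likelihood as an integral of suprema of empirical processes over half-spaces.
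\end{abstract}
\maketitle

\section{Introduction}
The question we settle is most easily stated for binary data.

\begin{exa}[Binary choice]\label{ex-bin}
A consumer with characteristics $W\in\R^d$ buys a product ($Y=1$) when $\ip{\gs}{W}$ is at least equal to an unobserved threshold, independent of $W$, and does not buy it ($Y=0$) otherwise. If $F$ is the distribution function of the threshold, then
\[
\P[Y=1\mid W=w]=F(\ip{\gs}{w}).
\]
A logistic $F$ gives the logit model. Here $F$ is unknown and we wish to estimate the unit vector $\gs$. The same model is called current status linear regression in survival analysis, where one coordinate of $W$ is an inspection time.
\end{exa}

Cosslett (1983) proposed to maximize the likelihood over both the direction and $F$, and proved that the resulting maximum likelihood estimator (MLE) $\hg$ is consistent. It needs no bandwidth and no penalty. Its rate of convergence has, however, remained unknown. The difficulty is that the profile likelihood is a step function of the direction, so that it has no score equation to be expanded.

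We consider the problem for an arbitrary one-parameter exponential family and establish the following facts, up to logarithmic factors.
\begin{itemize}
\item The error $|\hg-\gs|$ is at most $n^{-4/9}$.
\item It is also at least $n^{-4/9}$, with a probability tending to one and whichever maximizer is selected. In particular, the MLE is not $\sqrt n$-consistent.
\item The profile log-likelihood ratio at $\gs$ is of order $n^{1/9}$, so that Wilks' theorem fails.
\end{itemize}

Our use of level sets resembles an idea of Baraud and Chen (2020). They observed that, because the log-density of an exponential family is concave in its parameter, the complexity of the likelihood is governed by the upper level sets of the regression function, whatever the family. They combined this with a variance-sensitive bound for empirical processes over VC-subgraph classes, and obtained risk bounds for a robust estimator of the conditional distributions. Monotone single index functions do not form a VC-subgraph class, so their risk bound does not apply here. The upper level sets are nevertheless half-spaces. We decompose the likelihood one level at a time and apply their maximal inequality at each level. This shows that distant levels depend on disjoint parts of the sample, and the exponent $4/9$ comes from the resulting cancellations.

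The closest earlier results are upper bounds of order $n^{-1/3}$. They are due to Murphy, van der Vaart and Wellner (1999) for current status regression and to Balabdaoui, Durot and Jankowski (2019) for least squares. The question of $\sqrt n$-consistency is discussed in these papers, in Groeneboom and Hendrickx (2018) and in Balabdaoui and Groeneboom (2021). The simulations of Tanaka (2008) suggested an exponent close to $0.45$. The rate $n^{-1/2}$ is attained by other procedures, based on smoothing (Klein and Spady, 1993), on penalization (Murphy {\em et al.}, 1999) or on score equations (Groeneboom and Hendrickx, 2018). For the MLE itself, we know of no proof of a rate faster than $n^{-1/3}$ and of no lower bound excluding $n^{-1/2}$.

Section~\ref{s-set} describes the model and Section~\ref{s-main} contains the main result. Two probabilistic tools are given in Section~\ref{s-tools}. The remaining proofs are in Section~\ref{s-proofs}.

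\section{The statistical setting}\label{s-set}
Let $\nu$ be a $\sigma$-finite measure on $\R$ which is not concentrated at one point, and let $I$ be an open interval on which $A(\theta)=\log\int e^{\theta y}d\nu(y)$ is finite. For $\theta\in I$, let $Q_\theta$ be the distribution with density
\[
q_\theta(y)=e^{\theta y-A(\theta)}
\]
with respect to $\nu$. A general one-parameter family is put in this form by taking its sufficient statistic as the response. The mean $a=A'(\theta)$ ranges over the open interval $\cA=A'(I)$. For $a=A'(\theta)$ we set $p_a=q_\theta$ and $\omega(a)=1/A''(\theta)$.

We observe i.i.d.\ copies $(W_1,Y_1),\dots,(W_n,Y_n)$ of a pair $(W,Y)$, where $W$ is a bounded random vector of $\R^d$, $d\ge2$, with distribution $P_W$. For some unit vector $\gs$ and some nondecreasing function $\varphi^\star$ with values in $I$, the conditional distribution of $Y$ given $W$ is $Q_{\varphi^\star(U)}$, where
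\[
U=\ip{\gs}{W}.
\]
We denote by $X=W-U\gs$ the component of $W$ orthogonal to $\gs$, and by $F=A'\circ\varphi^\star$ the conditional mean of $Y$ given $U$. After a translation and a dilation of $W$, which do not affect the estimator, we take $[0,1]$ as the range of $U$. The distribution of $(W,Y)$ does not depend on $n$.

\subsection{Examples}
Example~\ref{ex-bin} corresponds to $A(\theta)=\log(1+e^\theta)$ and $I=\R$. Here are two other cases.

\begin{exa}[Monotone single index regression]
If $Y=F(\ip{\gs}{W})+\varepsilon$ with $\varepsilon$ centered Gaussian and independent of $W$, then $A$ is quadratic and the MLE is the least squares estimator.
\end{exa}

\begin{exa}[Counts]
The choice $A(\theta)=e^\theta$, $I=\R$, gives Poisson regression with an unknown increasing link.
\end{exa}

\section{The main results}\label{s-main}
\subsection{The estimation procedure}
The profile log-likelihood of a unit vector $\gamma$ is
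\[
\cL_n(\gamma)=\sup_\varphi\sum_{i=1}^n\log q_{\varphi(\ip{\gamma}{W_i})}(Y_i),
\]
where $\varphi$ ranges over the nondecreasing functions from $\R$ into $I$. Let $\Gamma$ be a subset of the unit sphere that contains a neighbourhood of $\gs$. One may take the whole sphere, or the directions allowed by a normalization such as fixing one coefficient to 1. Since $\cL_n(\gamma)$ only depends on how the numbers $\ip{\gamma}{W_i}$ are ordered, it takes finitely many values. We call MLE any maximizer $\hg$ of $\cL_n$ over $\Gamma$.

\subsection{The main assumptions and the performance of $\hg$}
We set $\rho(u)=\min\{u,1-u\}$.

\begin{ass}\label{a-link}
The function $F:[0,1]\to\cA$ has a positive Lipschitz derivative on $[0,1]$.
\end{ass}

\begin{ass}\label{a-des}
The pair $(U,X)$ has a density $g(u,x)$ with respect to $du\,d\mu(x)$ for some $\sigma$-finite measure $\mu$. Write $g(u)=\int g(u,x)d\mu(x)$. There exist $\kappa\ge0$ and $C_0\ge1$ such that, for $u\in(0,1)$ and $0<s\le\rho(u)/2$,
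\begin{gather}
C_0^{-1}\rho(u)^\kappa\le g(u)\le C_0\rho(u)^\kappa,\label{e-g}\\
\int\sup_{|u'-u|\le s}|g(u',x)-g(u,x)|\,d\mu(x)\le C_0\,s\,\rho(u)^{\kappa-1}.\label{e-lip}
\end{gather}
Moreover, for some $u_0\in(0,1)$, the covariance of $X$ given $U=u_0$ is nonsingular on the hyperplane orthogonal to $\gs$.
\end{ass}

If $W$ is uniform on a ball, the section at height $u$ is a ball of radius $\sqrt{u(1-u)}$ with a fixed center, and Assumption~\ref{a-des} holds with $\kappa=(d-1)/2$ for every $\gs$. If $W$ is uniform on a convex polytope with no edge orthogonal to $\gs$, it holds with $\kappa=d-1$. Indeed, the sections are then Lipschitz in $u$ for the Hausdorff distance and contain balls of radius proportional to $\rho(u)$. In both cases the uniform density may be replaced by any positive Lipschitz density on the same closed set.

\begin{thm}\label{t-main}
Under Assumptions~\ref{a-link} and~\ref{a-des}, there is a constant $C$ such that, with a probability tending to one, every MLE $\hg$ satisfies
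\begin{equation}\label{e-rate}
n^{-4/9}(\log n)^{-33}\le|\hg-\gs|\le Cn^{-4/9}(\log n)^2
\end{equation}
and
\begin{equation}\label{e-lr}
\tfrac12\,n^{1/9}(\log n)^{-13}\le\cL_n(\hg)-\cL_n(\gs)\le Cn^{1/9}(\log n)^4.
\end{equation}
\end{thm}

The lower bound in \eqref{e-rate} holds at each distribution that satisfies the assumptions, and it implies that $\sqrt n\,|\hg-\gs|\to\infty$ in probability. The loss is due to the estimator. When $W$ is uniform on a ball, for instance, the covariance between $Y$ and $W$ is a positive multiple of $\gs$, so the normalized empirical covariance is $\sqrt n$-consistent.

By \eqref{e-lr}, a confidence set $\{\gamma:\cL_n(\hg)-\cL_n(\gamma)\le z\}$ with a fixed threshold $z$ has a coverage probability that tends to zero.

The theorem determines the exponents of $n$. We have not optimized the powers of $\log n$ and we do not identify a limit distribution. Unbounded designs, and links that reach the boundary of $\cA$, are not covered.

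\subsection{From the likelihood to half-spaces}
For $a\in\cA$, let $B_a$ be the set of covariate values at which $F(U)>a$. For $B\subset\R^d$ define
\begin{align*}
S_a(B)&=\sum_{i=1}^n(Y_i-a)\left[\1_B(W_i)-\1_{B_a}(W_i)\right],\\
M_a(\gamma)&=\max_{t\in[-\infty,+\infty]}S_a(\{w:\ip{\gamma}{w}>t\}).
\end{align*}

\begin{prop}\label{p-level}
Let $L(\gamma)=\cL_n(\gamma)-\sum_{i=1}^n\log p_{F(U_i)}(Y_i)$. For every unit vector $\gamma$,
\[
L(\gamma)=\int_\cA M_a(\gamma)\,\omega(a)\,da.
\]
\end{prop}

For a fixed $\gamma$ this is the classical description of isotonic regression by its level sets; see Robertson, Wright and Dykstra (1988) and Jordan, M\"uhlemann and Ziegel (2022). As a function of $\gamma$, each $M_a$ is a maximum score criterion in the sense of Manski (1975), with the cube root behaviour described by Kim and Pollard (1990).

The following heuristic explains the exponent. Moving $\gamma$ by $\delta$ changes $M_a$ by a random amount of order $\sqrt{n\delta}$. Levels that are more than $n^{-1/3}$ apart are almost independent, so the integral fluctuates by $n^{-1/6}\sqrt{n\delta}$. Its mean decreases by about $n\delta^2$. These two quantities are equal for $\delta=n^{-4/9}$. Near independence across levels is also the basis of the work of Groeneboom (1985) and Durot (2007) on the global errors of monotone estimators.

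\section{A deviation inequality and a Gaussian comparison}\label{s-tools}
Theorem~2 of Baraud and Chen (2020) states the following. Let $\mathcal F$ be a countable VC-subgraph class of dimension at most $V\ge1$ with values in $[-1,1]$, and let $\zeta_1,\dots,\zeta_k$ be i.i.d.\ with $\sup_f\E f^2\le\sigma^2\le1$, where $\E f$ stands for $\E f(\zeta_1)$. Then $Z=\sup_f|\sum_{i\le k}(f(\zeta_i)-\E f)|$ satisfies
\begin{equation}\label{e-bc}
\E Z\le4.74\sqrt{kV\sigma^2l_\sigma}+90Vl_\sigma,\qquad l_\sigma=9.11+\log(1/\sigma^2).
\end{equation}
We use it in the following form. Relative deviation bounds of this type are well known; see Portier (2026) and the references therein.

\begin{lem}\label{l-dev}
Let $\mathcal F$ be a countable VC-subgraph class of dimension at most $V$ with values in $[-R,R]$, and let $n\ge3$. With a probability at least $1-n^{-11}$, for all $f\in\mathcal F$ and all $0\le m<m'\le2n$,
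\[
\Big|\sum_{m<i\le m'}(f(\zeta_i)-\E f)\Big|\le C(V)\left[\sqrt{(m'-m)\,\E f^2\,\log n}+R\log n\right].
\]
\end{lem}

\begin{proof}
We may take $R=1$. Fix $m,m'$ and $\sigma^2=2^{-j}$ with $0\le j\le\lceil\log_2n\rceil$, and let $Z$ be the supremum over the functions with $\E f^2\le\sigma^2$. By the inequality of Bousquet (2002), $Z\le2\E Z+C[\sqrt{(m'-m)\sigma^2x}+x]$ with a probability at least $1-e^{-x}$. Take $x=20\log n$, use \eqref{e-bc}, and apply a union bound over $m,m',j$. For each $f$, one of these values of $\sigma$ satisfies $\E f^2\le\sigma^2\le2\E f^2+1/n$.
\end{proof}

The lemma extends to classes whose elements are pointwise limits of elements of a countable subclass. This is the case of all the classes below.

We call a finite sequence $(\zeta_k)$ {\em locally dependent} if two subfamilies are independent whenever their index sets are at distance at least 20. The next lemma is a standard combination of Slepian's interpolation with Stein's method, as in R\"ollin (2013).

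\begin{lem}\label{l-clt}
Let $(\zeta_k)$ be locally dependent centered random vectors of $\R^p$ with $|\zeta_k|\le e_k$. Let $\Sigma$ be the covariance of $T=\sum_k\zeta_k$, and let $\mathcal N$ be a centered Gaussian vector with covariance $\Sigma'$. If $\phi$ has bounded continuous derivatives up to order three, then
\[
|\E\phi(T)-\E\phi(\mathcal N)|\le C(p)\Big[\|\nabla^2\phi\|_\infty|\Sigma-\Sigma'|+\|\nabla^3\phi\|_\infty\sum_ke_k^3\Big].
\]
\end{lem}

\begin{proof}
Take $\mathcal N$ independent of the $\zeta_k$ and set $T_s=\sqrt s\,T+\sqrt{1-s}\,\mathcal N$. Gaussian integration by parts gives
\[
2\frac{d}{ds}\E\phi(T_s)=\frac1{\sqrt s}\sum_k\E\ip{\zeta_k}{\nabla\phi(T_s)}-\ip{\Sigma'}{\E\nabla^2\phi(T_s)}.
\]
Let $T^k$ and $\widetilde T^k$ be the sums of the $\zeta_j$ over $|j-k|<20$ and $|j-k|<40$ respectively. Then $\zeta_k$ is independent of $T_s-\sqrt s\,T^k$, and $(\zeta_k,T^k)$ is independent of $T_s-\sqrt s\,\widetilde T^k$. By Taylor's formula, $s^{-1/2}\E\ip{\zeta_k}{\nabla\phi(T_s)}$ therefore differs from $\ip{\E[\zeta_k\otimes T^k]}{\E\nabla^2\phi(T_s)}$ by at most $C\|\nabla^3\phi\|_\infty\sum_{|j-k|<40}e_j^3$. Since $\sum_k\E[\zeta_k\otimes T^k]=\Sigma$, it remains to integrate over $s\in(0,1)$.
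\end{proof}

\section{Proofs}\label{s-proofs}
\subsection{Proof of Proposition~\ref{p-level}}
The derivative of $a\mapsto\log p_a(y)$ is $(y-a)\omega(a)$. Hence, for $z,z'\in\cA$,
\begin{equation}\label{e-cake}
\log p_z(y)-\log p_{z'}(y)=\int_\cA(y-a)\left[\1_{z>a}-\1_{z'>a}\right]\omega(a)\,da.
\end{equation}
On the sample, the upper level sets of a nondecreasing function of $\ip{\gamma}{w}$ have the form $\{i:\ip{\gamma}{W_i}>t\}$. Summing \eqref{e-cake} over the sample thus gives $L(\gamma)\le\int M_a\,\omega$.

These index sets are nested. Let $E_a$ be the smallest one that maximizes $\sum_{i\in E}(Y_i-a)$. If $a<a'$ then $E_{a'}\subset E_a$. Otherwise $E_{a'}$ would strictly contain $E_a$, and the sum of the $Y_i-a'$ over $E_{a'}\setminus E_a$ would be nonnegative. The sum of the $Y_i-a$ over this set would then be positive, which contradicts the choice of $E_a$.

Let $[z_-,z_+]\subset\cA$ contain the range of $F$ in its interior, and set $z_i=z_-+\int_{z_-}^{z_+}\1_{i\in E_a}da$. Then $z_i$ is a nondecreasing function of $\ip{\gamma}{W_i}$, and $\{i:z_i>a\}=E_a$ for almost all $a\in[z_-,z_+]$. By \eqref{e-cake}, $L(\gamma)\ge\int_{z_-}^{z_+}M_a\,\omega$. Outside the range of $F$ we have $M_a\ge0$, as is seen by taking $t=\pm\infty$. We conclude by monotone convergence.\qed

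\subsection{Notation and preliminary results}
From now on $n$ is large. The positive constants $c$ and $C$ do not depend on $n$ and may change from line to line. We set
\begin{gather*}
\lambda=\log n,\qquad h=n^{-1/3}\lambda,\qquad r_n=h/\sqrt\lambda,\qquad H(u)=h\,\rho(u)^{-\kappa/3},\\
\rho_n=(h\lambda)^{3/(3+\kappa)},\qquad\cU_n=[\rho_n,1-\rho_n].
\end{gather*}
We write $H$ and $\rho$ for $H(u)$ and $\rho(u)$. Then $n\rho_n^{\kappa+3}=\lambda^6$ and, for $u\in\cU_n$,
\begin{equation}\label{e-H}
nH^3\rho^\kappa=\lambda^3,\qquad h\le H\le\rho/\lambda,\qquad H\rho^\kappa\le h,\qquad H^2\rho^\kappa\le h^2.
\end{equation}
In particular, $\rho$ and $H$ vary by a factor $1+o(1)$ within distance $100H$ of $u$.

The letter $b$ denotes a vector orthogonal to $\gs$, and $\gamma_b=(\gs-b)/|\gs-b|$. Every unit vector with $\ip{\gamma}{\gs}>0$ has this form, and
\[
\tfrac12\min\{|b|,1\}\le|\gamma_b-\gs|\le|b|.
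\]
Let $B(b,t)$ be the half-space $\{U-\ip bX>t\}$. We have
\[
\E S_a(B)=-nD_a(B)\quad\text{with}\quad D_a(B)=\E\left[|F(U)-a|\,\1_{B\triangle B_a}(W)\right].
\]
When $a=F(u)$, we write $S_u(b,t)$ and $D_u(b,t)$ for $S_a(B(b,t))$ and $D_a(B(b,t))$.

The density of $U-\ip bX$ is $g_b(t)=\int g(t+\ip bx,x)d\mu(x)$. For $u\in\cU_n$, $|b|\le r_n$ and $|t-u|\le4H$, Assumption~\ref{a-des} gives
\begin{equation}\label{e-gb}
|g_b(t)-g(u)|\le\int|g(t+\ip bx,x)-g(u,x)|\,d\mu(x)\le Cg(u)H/\rho.
\end{equation}

By \eqref{e-lip}, the conditional distribution of $X$ given $U=u$ is locally Lipschitz in total variation. We may therefore fix a compact interval $J\subset(0,1)$, of positive length, on a neighbourhood of which the conditional covariance of $X$ is uniformly nonsingular.

\begin{lem}\label{l-D}
For all $a\in F(J)$, all unit vectors $\gamma$ and all $t$,
\[
D_a(\{w:\ip\gamma w>t\})\ge c\,|\gamma-\gs|^2.
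\]
\end{lem}

\begin{proof}
Let $a=F(u)$. Since $W$ is bounded we may take $t$ finite. Suppose that $\gamma=\gamma_b$ and write the half-space as $B(b,u+z)$. Then
\[
D_u(b,u+z)=\int\!\!\int_u^{u+z+\ip bx}(F(u')-F(u))\,g(u',x)\,du'\,d\mu(x).
\]
Let $s^2=z^2+|b|^2$. For $s$ smaller than some constant $s_0$, \eqref{e-lip} shows that this is at least
\[
c\int(z+\ip bx)^2g(u,x)\,d\mu(x)-Cs^3\ge c's^2.
\]
It is also nondecreasing along the rays from the origin in the variable $(z,b)$. Hence it is always at least $c'\min\{|b|^2,s_0^2\}$.

If $\ip{\gamma}{\gs}\le0$, then for each $x$ the section of the symmetric difference contains one of the intervals $(u-s,u)$ and $(u,u+s)$. So $D_a\ge cs^2(g(u)-Cs)$, and we take for $s$ a small constant.
\end{proof}

We extend the sample to an infinite i.i.d.\ sequence and let $N$ be an independent Poisson variable with mean $n$. The first $N$ observations form a Poisson process, which we call the Poisson sample. We fix $a_-<F(0)$ and $a_+>F(1)$ in $\cA$. Let $\mathcal H$ consist of the open half-spaces, $\varnothing$ and $\R^d$. Each $B_a$ coincides with an element of $\mathcal H$ on the support of $W$.

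\begin{lem}\label{l-good}
There is an event $\Omega$ of probability at least $1-n^{-10}$ on which $|N-n|\le\lambda\sqrt n$ and the following holds. For all $B,B'\in\mathcal H$, $a\in[a_-,a_+]$ and $0\le m<m'\le2n$, with $f(w,y)=(y-a)(\1_B-\1_{B'})(w)$ and $P_\triangle=P_W(B\triangle B')$,
\begin{gather}
\Big|\sum_{m<i\le m'}(f(W_i,Y_i)-\E f)\Big|\le C\left[\sqrt{(m'-m)P_\triangle\lambda}+\lambda^2\right],\label{e-E1}\\
\#\{i\le2n:W_i\in B\triangle B'\}\le C(nP_\triangle+\lambda),\label{e-E2}\\
\max_{i\le2n}\int_\cA\left[(Y_i-z)_+\1_{z>a_+}+(z-Y_i)_+\1_{z<a_-}\right]\omega(z)\,dz\le C\lambda.\label{e-E3}
\end{gather}
\end{lem}

\begin{proof}
The conditional distributions of $Y$ have uniformly exponential tails. Clipping the responses at $\pm C\lambda$ thus changes none of the first $2n$ of them, except with probability $n^{-11}$, and changes $\E f$ by at most $1/n$. After clipping, the subgraph of $f$ is a fixed Boolean combination of four half-spaces, so these functions form a VC-subgraph class. Moreover $\E f^2\le CP_\triangle$. Lemma~\ref{l-dev} gives \eqref{e-E1}, and it gives \eqref{e-E2} in the same way.

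Let $a_+=A'(\theta_+)$ and $\Psi(y)=\int_\cA(y-z)_+\1_{z>a_+}\omega(z)dz$. By \eqref{e-cake}, $\Psi(y)=\sup_{\theta\ge\theta_+}\log(q_\theta/q_{\theta_+})(y)$. For $\theta\le\theta_+$, stochastic monotonicity and Chernoff's bound give $Q_\theta([y,\infty))\le e^{-\Psi(y)}$. As $\Psi$ is nondecreasing, $\P[\Psi(Y)>x]\le e^{-x}$. The lower tail is symmetric, which proves \eqref{e-E3}. The bound on $N$ is a Poisson tail bound.
\end{proof}

\subsection{Localization}
\begin{prop}\label{p-loc}
On $\Omega$, the following statements hold both for the original sample and for the Poisson sample.
\begin{enumerate}
\item[(a)] For all $\gamma$, $\int_{\cA\setminus F(\cU_n)}|M_a(\gamma)|\,\omega(a)\,da\le C\lambda^6$.
\item[(b)] If $L(\gamma)\ge0$, then $\gamma=\gamma_b$ with $|b|\le r_n$.
\item[(c)] For $u\in\cU_n$ and $|b|\le r_n$, all the maximizers of $S_u(b,\cdot)$ lie in $[u-H,u+H]$.
\item[(d)] For $u\in\cU_n$, $|b|,|b'|\le r_n$ and $|t-u|\le H$,
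\[
|S_u(b,t)-S_u(b',t)|\le C\lambda^2\left[1+\sqrt{n|b-b'|\rho^\kappa}\right].
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $m\in\{n,N\}$ be the sample size. For $a\in[a_-,a_+]$ and $B\in\mathcal H$, write $D=D_a(B)$ and $P_\triangle=P_W(B\triangle B_a)$. By \eqref{e-E1},
\begin{equation}\label{e-basic}
|S_a(B)+mD|\le C\left[\sqrt{nP_\triangle\lambda}+\lambda^2\right].
\end{equation}

(a) By symmetry it suffices to treat the levels below $F(\rho_n)$.

For $a<a_-$ we have $S_a(B)=\sum_{W_i\notin B}(a-Y_i)\le S_{a_-}(B)$. Since $D_{a_-}(B)\ge cP_W(B^c)$, \eqref{e-basic} and \eqref{e-E2} show that $S_{a_-}(B)$ can only be positive when $B^c$ contains at most $C\lambda^2$ sample points. For a given $\gamma$ these sets are nested. Hence $0\le M_a(\gamma)\le\sum_{i\in E}(a-Y_i)_+$, where $E$ has at most $C\lambda^2$ elements and does not depend on $a$. By \eqref{e-E3}, these levels contribute at most $C\lambda^3$.

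For $a=F(0)-s\ge a_-$ with $s>\rho_n$, we have $P_\triangle\le D/s$. Maximizing in \eqref{e-basic} over $D$ gives $0\le M_a\le C(\lambda/s+\lambda^2)$. These levels contribute at most $C\lambda^2$.

For $F(0)-\rho_n\le a\le F(\rho_n)$, splitting according to whether $U\le2\rho_n$ gives $P_\triangle\le C(\rho_n^{\kappa+1}+D/\rho_n)$. Hence $M_a\le C\lambda^{7/2}/\rho_n$. Also $D_a(\R^d)\le C\rho_n^{\kappa+2}$, so that $M_a\ge S_a(\R^d)\ge-C\lambda^6/\rho_n$. This range of levels has length at most $C\rho_n$.

(b) The density of $F(U)$ is bounded, so $P_\triangle\le Cs+D/s$ for all $s>0$, whence $P_\triangle\le C\sqrt D$. By \eqref{e-basic}, $S_a(B)\le-mD/2+Cn^{1/3}\lambda^{2/3}$. Proposition~\ref{p-level}, Lemma~\ref{l-D} and (a) then give
\[
L(\gamma)\le-cn|\gamma-\gs|^2+Cn^{1/3}\lambda^{2/3}.\]
Thus $L(\gamma)\ge0$ implies $|\gamma-\gs|\le Cn^{-1/3}\lambda^{1/3}=o(r_n)$.

(c) Let $|t-u|>H$. Since $r_n=o(H)$, the set $B(b,t)\triangle B_a$ contains one of the strips $\{0<\pm(U-u)<3H/4\}$. Its part where $|U-u|>H/2$ has probability at least $cH\rho^\kappa$, and its other part has probability at most $CH\rho^\kappa$. Hence $P_\triangle\ge cH\rho^\kappa$ and $D\ge cHP_\triangle$. By \eqref{e-H}, the right-hand side of \eqref{e-basic} is then $o(nHP_\triangle)$, and
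\[
S_u(b,t)\le-cnH^2\rho^\kappa=-c\lambda^3/H.
\]
For $t=u$, we have $P_\triangle\le CH\rho^\kappa$ and $D\le Cr_n^2\rho^\kappa\le CH^2\rho^\kappa/\lambda$. This gives $S_u(b,u)\ge-C\lambda^2/H$, which is larger.

(d) Let $s=|b-b'|$. By \eqref{e-gb}, $B(b,t)\triangle B(b',t)$ has probability at most $Cs\rho^\kappa$, and $|F(U)-F(u)|\le CH$ on this set. By \eqref{e-E1}, the difference is at most $C[nsH\rho^\kappa+\sqrt{ns\rho^\kappa\lambda}+\lambda^2]$. Finally $s\le H$, so $nsH\rho^\kappa\le\lambda^{3/2}\sqrt{ns\rho^\kappa}$ by \eqref{e-H}.
\end{proof}

From now on, $S_u$ is computed from the Poisson sample and $L$ from the original one. For $u\in\cU_n$ and $|b|\le r_n$, set
\[
t_b=u-\ip{b}{\E[X\mid U=u]},\qquad\tau_b(t)=\frac1{g(u)}\int_{t_b}^tg_b(s)\,ds.
\]
By \eqref{e-gb}, $\tau_b$ is increasing on $[u-4H,u+4H]$ and satisfies there
\begin{equation}\label{e-tau}
\tau_b(t)=t-t_b+O(H^2/\rho).
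\end{equation}
It therefore maps some closed interval $T_u(b)$ onto $[-2H,2H]$, and
\[
[u-H,u+H]\subset T_u(b)\subset[u-3H,u+3H].
\]
We define the localized criterion by
\[
G_u(b)=\max_{t\in T_u(b)}S_u(b,t),\qquad G(b)=\int_{\cU_n}G_u(b)\,\omega(F(u))F'(u)\,du.
\]
The weight in this integral lies between two positive constants. The variable $G_u(b)$ only depends on the observations with $|U_i-u|\le4H$.

For $|t-u|\le H$ we have $P_W(B(b,t)\triangle B_{F(u)})\le Ch$ and $D_u(b,t)\le Ch^2$, by \eqref{e-H}. On $\Omega$, \eqref{e-E1} shows that the observations with indices between $n$ and $N$ contribute to $S_u(b,t)$ at most
\[
C\left[\lambda\sqrt n\,h^2+(\lambda^2\sqrt n\,h)^{1/2}+\lambda^2\right]\le Cn^{1/12}\lambda^2
\]
in absolute value. With Propositions~\ref{p-level} and~\ref{p-loc}, we obtain
\begin{equation}\label{e-LG}
\sup_{|b|\le r_n}|L(\gamma_b)-G(b)|\le Cn^{1/12}\lambda^2\quad\text{on }\Omega.
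\end{equation}

\subsection{The expectation of the localized criterion}
The expectation of $G(b)$ contains an overfitting term of order $n^{1/3}$. The next result shows that this term hardly depends on $b$.

\begin{prop}\label{p-mean}
For $|b|\le r_n$,
\[
-Cn|b|^2-C\lambda^4\le\E[G(b)-G(0)]\le-cn|b|^2+C\lambda^4.
\]
\end{prop}

\begin{proof}
Fix $u\in\cU_n$ and let $a=F(u)$. To each observation with $U_i-\ip b{X_i}\in T_u(b)$, associate $z_i=\tau_b(U_i-\ip b{X_i})$. Then $G_u(b)=S_u(b,t_b)+O_u(b)$ with
\[
O_u(b)=\max_{|z|\le2H}\sum_i(Y_i-a)\left[\1_{z_i>z}-\1_{z_i>0}\right].
\]
The $z_i$ form a homogeneous Poisson process on $[-2H,2H]$ with intensity $ng(u)$, whatever $b$. Given the $z_i$, the marks $Y_i$ are independent, and the mark of a point $z=\tau_b(t)$ has the density
\[
\overline p_{b,z}=\frac1{g_b(t)}\int p_{F(t+\ip bx)}\,g(t+\ip bx,x)\,d\mu(x).
\]

The map $a\mapsto p_a$ is twice continuously differentiable from $\cA$ into the space $\mathbb L_1((1+y^2)\nu)$. Let $\dot p_a$ be its derivative. In this space,
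\[
p_{F(t+\ip bx)}=p_a+F'(u)(t-u+\ip bx)\,\dot p_a+O(H^2).
\]
We average this expansion over $x$. By \eqref{e-gb}, the average of $t-u+\ip bx$ is $t-t_b+O(H^2/\rho)$. With \eqref{e-tau} we obtain
\[
\overline p_{b,z}=p_a+F'(u)\,z\,\dot p_a+O(H^2/\rho),
\]
and the main term does not depend on $b$.

Use the same points $z_i$ for $b$ and for $0$, and couple the two marks of each point maximally. Their expected absolute difference is at most $\int|y|\,|\overline p_{b,z}-\overline p_{0,z}|\,d\nu\le CH^2/\rho$. The two maxima differ by at most the sum of these differences. Therefore
\[
|\E O_u(b)-\E O_u(0)|\le Cng(u)H^3/\rho\le C\lambda^3/\rho,
\]
and the integral of this bound over $\cU_n$ is at most $C\lambda^4$.

Finally, $S_u(0,t_0)=0$ and $\E S_u(b,t_b)=-nD_u(b,t_b)$. We have $0\le D_u(b,t_b)\le C|b|^2$ for all $u\in\cU_n$, and $D_u(b,t_b)\ge c|b|^2$ for $u\in J$ by Lemma~\ref{l-D}.
\end{proof}

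\subsection{Proof of the upper bounds in Theorem~\ref{t-main}}
Let $u_1=\rho_n$ and $u_{k+1}=u_k+H(u_k)$, as long as $u_k\in\cU_n$. Write $H_k=H(u_k)$ and $\varrho_k=\rho(u_k)$. Then $\sum_kH_k\le2$ and $\sum_kH_k/\varrho_k\le C\lambda$. We decompose $G(b)-G(b')=\sum_k\xi_k(b,b')$ with
\[
\xi_k(b,b')=\int_{[u_k,u_{k+1})\cap\cU_n}[G_u(b)-G_u(b')]\,\omega(F(u))F'(u)\,du.
\]
The $k$-th term only depends on the Poisson sample in the strip $|U-u_k|\le6H_k$. Two strips whose indices differ by at least 20 are disjoint, so these terms are locally dependent.

If $|b-b'|\le s$, parts (c) and (d) of Proposition~\ref{p-loc} give, on $\Omega$,
\begin{equation}\label{e-ek}
|\xi_k(b,b')|\le e_k(s):=C\lambda^2H_k\left[1+\sqrt{ns\varrho_k^\kappa}\right],\qquad\sum_ke_k(s)^2\le C\lambda^4(1+nhs).
\end{equation}
Let $\overline\xi_k$ be $\xi_k$ clipped at $\pm e_k(s)$. The clipped terms remain locally dependent. The variable $\sum_k|\xi_k-\overline\xi_k|$ vanishes on $\Omega$ and is at most $C\sum_{i\le N}(1+|Y_i|)$, whose $\mathbb L_4$-norm is at most $Cn$. By H\"older's inequality,
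\begin{equation}\label{e-clip}
\Big\|\sum_k|\xi_k-\overline\xi_k|\Big\|_2\le1.
\end{equation}

Take $b'=0$ and $s=|b|$. We split the $\overline\xi_k$ into 20 subsequences of independent variables and apply Hoeffding's inequality to each. With a probability at least $1-n^{-d-1}$,
\[
\sum_k(\overline\xi_k-\E\overline\xi_k)\le C\lambda^{5/2}\sqrt{1+nh|b|}.
\]
We apply this to each point of a $1/n$-net of the ball $\{|b|\le r_n\}$ with at most $n^d$ points. By \eqref{e-ek}, $|G(b)-G(b')|\le C\lambda^2$ on $\Omega$ when $|b-b'|\le1/n$. Using \eqref{e-clip}, Proposition~\ref{p-mean} and \eqref{e-LG}, we conclude that, with a probability tending to one, for all $|b|\le r_n$,
\begin{equation}\label{e-up}
L(\gamma_b)-L(\gs)\le-cn|b|^2+C\lambda^3n^{1/3}|b|^{1/2}+Cn^{1/12}\lambda^2.
\end{equation}

Every MLE satisfies $L(\hg)\ge L(\gs)\ge0$. By Proposition~\ref{p-loc}(b), on $\Omega$ it is of the form $\gamma_b$ with $|b|\le r_n$. The right-hand side of \eqref{e-up} is negative when $|b|\ge C'n^{-4/9}\lambda^2$ with $C'$ large enough, and it never exceeds $Cn^{1/9}\lambda^4$. This proves the upper bounds in \eqref{e-rate} and \eqref{e-lr}.\qed

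\subsection{A lower bound on the variance of the increments}
We fix a unit vector $v$ orthogonal to $\gs$ and an integer $K\ge1$, on which the constants may now depend. We set
\[
\delta=n^{-4/9}\lambda^{-8},\qquad\ell=\delta\lambda^9,\qquad\eta=n^{1/9}\lambda^{-13}.
\]
Let $\widehat t_u(b)$ be the smallest maximizer of the right-continuous step function $S_u(b,\cdot)$ over $T_u(b)$, and let $\widehat t_u=\widehat t_u(0)$. For $u\in J$ we have $H\le Ch$.

The conditional variance of $Y$ is bounded from below and its conditional fourth moment from above. Hence there is $c_0>0$ such that each of the events $\{Y\le F(U)-c_0\}$ and $\{Y\ge F(U)+c_0\}$ has probability at least $c_0$ given $U$.

We first show that the maximum of $S_u(0,\cdot)$ is a sharp peak. The argument is a Poisson version of the hazard rate argument used for Gaussian maxima by Chernozhukov, Chetverikov and Kato (2015).

\begin{lem}\label{l-peak}
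For $u\in J$, with a probability $1-o(1)$ uniformly in $u$,
\[
S_u(0,\widehat t_u)-S_u(0,t)\ge\lambda^{-2}\sqrt{n|t-\widehat t_u|}\quad\text{whenever }\ell\le|t-\widehat t_u|\le\lambda h.
\]
\end{lem}

\begin{proof}
Up to a term that does not depend on $t$, $S_u(0,t)$ equals
\[
s(t)=\sum_{i\le N}(F(u)-Y_i)\1_{U_i\le t}.
\]
Let $\overline t$ be the smallest maximizer of $s$ over $[0,1]$. On $\Omega$ it equals $\widehat t_u$ and lies in $[u-H,u+H]$.

Fix $r\in[\ell/2,\lambda h]$, let $\mathcal C_j=[jr,(j+1)r)$, and consider a cell $\mathcal C_j$ that meets $[u-H,u+H]$. The observations with $U_i\in\mathcal C_{j-1}$ and $Y_i\le F(U_i)-c_0$ can be generated as the first $\mathsf N$ terms of an i.i.d.\ sequence, where $\mathsf N$ is Poisson with a mean $m\ge cnr$. We condition on this sequence and on the rest of the Poisson sample, which are independent of $\mathsf N$.

Increasing $\mathsf N$ by one adds to $s$ a constant, at least $c_0/2$, from some point of $\mathcal C_{j-1}$ onwards. If $\overline t\in\mathcal C_j$, this does not change $\overline t$. Hence $\{\overline t\in\mathcal C_j\}=\{\mathsf N\ge k_*\}$ for some $k_*\le\infty$, and on this event
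\[
s(\overline t)-\sup_{t<(j-1)r}s(t)\ge c_0(\mathsf N-k_*)/2.
\]

Let $k_0=m+3\sqrt{m\lambda}$, so that $\P[\mathsf N>k_0]\le n^{-2}$. For $k\le k_0$ and $0\le l\le\sqrt{m/\lambda}$,
\[
\frac{\P[\mathsf N=k+l]}{\P[\mathsf N=k]}\ge\left(1+4\sqrt{\lambda/m}\right)^{-l}\ge e^{-4}.
\]
Summing over $l$ gives $\P[\mathsf N=k]\le C\sqrt{\lambda/m}\,\P[\mathsf N\ge k]$. We sum this over the at most $C\lambda^{-2}\sqrt{nr}$ relevant values of $k\ge k_*$ and remove the conditioning:
\[
\P\Big[\overline t\in\mathcal C_j,\ s(\overline t)-\sup_{t<(j-1)r}s(t)\le2\lambda^{-2}\sqrt{nr}\Big]\le C\lambda^{-3/2}\,\P[\overline t\in\mathcal C_j]+n^{-2}.
\]
The same bound holds for the supremum over $t\ge(j+2)r$. To see this, use the observations with $U_i\in\mathcal C_{j+1}$ and $Y_i\ge F(U_i)+c_0$, each of which lowers $s$ from its position onwards.

Summing over $j$, we find that, outside $\Omega^c$ and an event of probability at most $C\lambda^{-3/2}$, the claimed inequality holds for $2r\le|t-\widehat t_u|\le4r$. A union bound over $O(\lambda)$ dyadic values of $r$ completes the proof.
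\end{proof}

\begin{prop}\label{p-var}
For $1\le j\le K$, $\Var[G(j\delta v)-G(0)]\ge c\lambda^2\eta^2$.
\end{prop}

\begin{proof}
Let $b=j\delta v$, $Z_i=\ip v{X_i}$ and $\chi_i=\1\{Y_i\le F(U_i)-c_0\}$. Let $\mathcal G$ be the $\sigma$-algebra generated by $N$ and the pairs $(U_i,Y_i)$. The variables $G(0)$ and $\widehat t_u$ are $\mathcal G$-measurable. Given $\mathcal G$, the $X_i$ are independent, and $X_i$ has the distribution of $X$ given $U=U_i$. We shall bound from below the correlation of $G(b)-G(0)$ with
\[
\Lambda=\sum_{i\le N}\alpha_i\chi_i\left(Z_i-\E[Z_i\mid\mathcal G]\right),\quad\text{where}\quad\alpha_i=\int_J\1\{|\widehat t_u-U_i|\le3\ell\}\,du.
\]

\smallskip\noindent{\em Step 1: the variance of $\Lambda$.} Since $|\widehat t_u-u|\le Ch$ and $\ell\le h$, we have $\alpha_i\le Ch$. By \eqref{e-E2}, $\sum_i\alpha_i\le Cn\ell$ on $\Omega$, and this sum never exceeds $N$. Hence
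\begin{equation}\label{e-VL}
\E[\Lambda\mid\mathcal G]=0,\qquad\E\Lambda^2\le C\,\E\sum_i\alpha_i^2\le Chn\ell.
\end{equation}

\smallskip\noindent{\em Step 2: monotonicity.} Given $\mathcal G$, let $(X_i')$ be an independent copy of $(X_i)$ and let $Z_i'=\ip v{X_i'}$. A superscript $(i)$ indicates that $X_i$ is replaced by $X_i'$. By exchangeability of $X_i$ and $X_i'$,
\[
\operatorname{Cov}(Z_i,G(b)\mid\mathcal G)=\E\left[(Z_i'-Z_i)_+\left(G^{(i)}(b)-G(b)\right)\mid\mathcal G\right].
\]
Suppose that $\chi_i=1$ and $Z_i'>Z_i$. The $i$-th observation only affects the levels $u$ with $|U_i-u|\le4H$, and for these $F(u)-Y_i\ge c_0/2$. Evaluating the modified criterion at $\widehat t_u(b)$ gives, for every $u\in\cU_n$,
\[
G_u^{(i)}(b)-G_u(b)\ge\frac{c_0}2\,\1\{U_i-j\delta Z_i'\le\widehat t_u(b)<U_i-j\delta Z_i\}.
\]
Define the nonnegative variables
\[
f_i(t)=\chi_i\,(Z_i'-Z_i)_+\,\1\{U_i-j\delta Z_i'\le t<U_i-j\delta Z_i\}.
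\]
We have shown that
\begin{equation}\label{e-cov}
\E\left[\Lambda\,(G(b)-G(0))\right]\ge c\int_J\E\Big[\sum_{i\le N}\alpha_if_i(\widehat t_u(b))\Big]du.
\end{equation}

\smallskip\noindent{\em Step 3: the sums of the $f_i$.} Let $t$ be within $Ch$ of $J$. Only the values of $U_1$ within $C\delta$ of $t$ contribute to $\E f_1(t)$. For these, we may replace the conditional distribution of $(Z_1,Z_1')$ given $U_1$ by that given $U_1=t$, with an error $O(\delta)$ in total variation. Integrating over $U_1$ then gives
\[
\E f_1(t)\ge c\delta\,\E\left[(Z_1'-Z_1)_+^2\mid U_1=t\right]-C\delta^2\ge c'\delta,
\]
because the conditional expectation equals $\Var(Z_1\mid U_1=t)$. As a function of $t$, $f_i(t)$ is a multiple of the indicator of an interval. The class indexed by $t$ therefore cuts at most $2k+1$ subsets out of $k$ points and is VC-subgraph. Also $\E f_1(t)^2\le C\,\E f_1(t)$. By Lemma~\ref{l-dev}, with a probability tending to one,
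\begin{equation}\label{e-count}
\sum_{i\le N}f_i(t)\ge cn\delta\quad\text{for all $t$ within $Ch$ of $J$.}
\end{equation}

\smallskip\noindent{\em Step 4: stability of the maximizer.} Fix $u\in J$. With a probability at least $1/2$, the event $\Omega$, the conclusion of Lemma~\ref{l-peak} and \eqref{e-count} all hold. We work on this event. By Proposition~\ref{p-loc}(d),
\[
S_u(0,\widehat t_u)-S_u(0,\widehat t_u(b))\le C\lambda^2\sqrt{n\delta}<\lambda^{-2}\sqrt{n\ell}.
\]
Hence $|\widehat t_u(b)-\widehat t_u|<\ell$ by Lemma~\ref{l-peak}.

Now let $\epsilon=n^{-1/3}\lambda^{-3}$, and let $u'\in J$ satisfy $|u'-u|\le\epsilon$. Suppose that $r=|\widehat t_{u'}-\widehat t_u|$ is at least $\ell$, and note that $r\le Ch$. Between $\widehat t_u$ and $\widehat t_{u'}$, the increments of $S_u(0,\cdot)$ and $S_{u'}(0,\cdot)$ differ by $|F(u')-F(u)|$ times the number of $U_i$ in this interval. Since $\widehat t_{u'}$ maximizes $S_{u'}(0,\cdot)$, \eqref{e-E2} gives
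\[
S_u(0,\widehat t_u)-S_u(0,\widehat t_{u'})\le C\epsilon nr\le C\epsilon\sqrt{nh}\,\sqrt{nr}=C\lambda^{-5/2}\sqrt{nr}.
\]
This contradicts Lemma~\ref{l-peak}, so that $|\widehat t_{u'}-\widehat t_u|<\ell$.

If $f_i(\widehat t_u(b))>0$, then $|U_i-\widehat t_u(b)|\le C\delta\le\ell$. By the two preceding bounds, $|U_i-\widehat t_{u'}|\le3\ell$ for all $u'\in J$ within $\epsilon$ of $u$, and thus $\alpha_i\ge\epsilon$. With \eqref{e-count}, the right-hand side of \eqref{e-cov} is at least $cn\delta\epsilon$. The Cauchy--Schwarz inequality and \eqref{e-VL} now give
\[
\Var[G(b)-G(0)]\ge\frac{c\,(n\delta\epsilon)^2}{hn\ell}=c\,n^{2/3}\delta\lambda^{-16}=c\lambda^2\eta^2.\qedhere
\]
\end{proof}

\subsection{Proof of the lower bounds in Theorem~\ref{t-main}}
We show that the increments of $G$ along the grid $\{j\delta v\}$ are almost stationary, so that the origin is unlikely to be the best point of the grid. For $0\le i\le K$, define
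\[
V_i=(V_{i,j})_{|j|\le K},\qquad V_{i,j}=G((i+j)\delta v)-G(i\delta v).
\]
Let $\overline\xi_k^{\,i}$ be the vector of the $k$-th terms of these increments, each clipped at $\pm e_k$ with $e_k=e_k(K\delta)$. Let $\overline V_i=\sum_k(\overline\xi_k^{\,i}-\E\overline\xi_k^{\,i})$ and let $\Sigma_i$ be its covariance.

By Proposition~\ref{p-mean}, $|\E V_i|\le C(n\delta^2+\lambda^4)=o(\eta)$. With \eqref{e-clip}, this gives $\E|V_i-\overline V_i|=o(\eta)$. By \eqref{e-H} and \eqref{e-ek},
\begin{equation}\label{e-third}
e_k\le C\lambda^2(H_k+h\sqrt{n\delta})\le C\lambda^2,\qquad\sum_ke_k^3\le C\lambda^6nh\delta=o(\eta^3).
\end{equation}

\smallskip\noindent{\em Step 1: comparison of the covariances.} Let $b_0=i\delta v$ and apply to the Poisson sample the shear $(U,X,Y)\mapsto(U-\ip{b_0}X,X,Y)$. The result is a Poisson process with intensity
\[
n\,g(u+\ip{b_0}x,x)\,p_{F(u+\ip{b_0}x)}(y).
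\]
Consider the absolute difference between this intensity and the original one. By \eqref{e-lip} and the smoothness of $a\mapsto p_a$, its integral against $1+y^2$ over the strip $|u-u_k|\le6H_k$ is at most
\[
m_k=CnH_k\delta\varrho_k^{\kappa-1}.
\]
We couple the sheared process with a copy of the original Poisson sample, in such a way that the points belonging to only one of them form a Poisson process whose intensity is this absolute difference. Let $R_k$ be the sum of $1+|Y|$ over those of these points that lie in the $k$-th strip. Then $\|R_k\|_2\le C(m_k+1)$.

The difference $S_u(b_0+b,t)-S_u(b_0,t')$ is the same function of the sheared process as $S_u(b,t)-S_u(0,t')$ is of the original one. Except with probability $2n^{-10}$, Proposition~\ref{p-loc}(c) applies both to the Poisson sample and to its copy, and all the maxima may be taken over $[u-H,u+H]$. For $u\in[u_k,u_{k+1})\cap\cU_n$ and $b=j\delta v$, the increment $G_u(b_0+b)-G_u(b_0)$ then differs by at most $CR_k$ from the increment $G_u(b)-G_u(0)$ of the copy. Clipping is 1-Lipschitz, so $\overline\xi_k^{\,i}$ is within $CH_k(m_k+1)$ in $\mathbb L_2$ of the vector $\overline\xi_k^{\,0}$ of the copy.

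Only the pairs with $|k-k'|<20$ contribute to the covariances, and for these $e_{k'}\le Ce_k$. By \eqref{e-H} and \eqref{e-third}, $e_km_k\le C\lambda^2h^2(n\delta)^{3/2}/\varrho_k$. Therefore
\[
|\Sigma_i-\Sigma_0|\le C\sum_ke_kH_k(m_k+1)\le C\lambda^3h^2(n\delta)^{3/2}+C\lambda^2\le Cn^{1/6}=o(\eta^2).
\]

\smallskip\noindent{\em Step 2: Gaussian approximation.} Let $\mathcal N=(\mathcal N_j)_{|j|\le K}$ be centered Gaussian with covariance $\Sigma_0$. Let $\phi$ be a fixed bounded function with bounded continuous derivatives up to order three. Lemma~\ref{l-clt}, Step~1 and \eqref{e-third} give
\begin{equation}\label{e-comp}
\E\phi(V_i/\eta)-\E\phi(\mathcal N/\eta)\longrightarrow0\qquad\text{for }0\le i\le K.
\end{equation}
By Proposition~\ref{p-var} and \eqref{e-clip}, $\Var(\mathcal N_j/\eta)\to\infty$ for $1\le j\le K$. Taking for $\phi$ a compactly supported function of the $j$-th coordinate that dominates $\1_{[-2,2]}$, we get
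\begin{equation}\label{e-tie}
\P\left[|V_{i,j}|\le2\eta\right]\longrightarrow0\qquad\text{for }0\le i\le K,\ 1\le j\le K.
\end{equation}

\smallskip\noindent{\em Step 3: conclusion.} Let $E_i(s)=\{\max_{|j|\le K}V_{i,j}\le s\eta\}$. Applying \eqref{e-comp} to a smooth function that lies between the indicators of $(-\infty,1]^{2K+1}$ and $(-\infty,2]^{2K+1}$, we obtain
\[
\P[E_0(1)]\le\P[E_i(2)]+o(1)\qquad\text{for }1\le i\le K.
\]
If $E_i(2)$ and $E_{i'}(2)$ both occur with $1\le i<i'\le K$, then $|V_{i,i'-i}|\le2\eta$. By \eqref{e-tie} and Bonferroni's inequality, $\sum_{i=1}^K\P[E_i(2)]\le1+o(1)$. Hence $\limsup_n\P[E_0(1)]\le1/K$.

On $\Omega\setminus E_0(1)$, some $b=j\delta v$ with $|j|\le K$ satisfies $G(b)-G(0)>\eta$, and $\gamma_b\in\Gamma$ for large $n$. Since $n^{1/12}\lambda^2=o(\eta)$, \eqref{e-LG} yields $\max_\Gamma L-L(\gs)\ge\eta/2$. As $K$ is arbitrary, this inequality holds with a probability tending to one. It is the lower bound in \eqref{e-lr}.

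Finally, if $|\gamma-\gs|\le n^{-4/9}\lambda^{-33}$, then $\gamma=\gamma_b$ with $|b|\le2n^{-4/9}\lambda^{-33}$. On the event where \eqref{e-up} holds, all such $\gamma$ satisfy
\[
L(\gamma)-L(\gs)\le Cn^{1/9}\lambda^{-27/2}+Cn^{1/12}\lambda^2=o(\eta).
\]
With a probability tending to one, none of them is a maximizer. This proves the lower bound in \eqref{e-rate}.\qed

\begin{thebibliography}{99}
\bibitem{BDJ} Balabdaoui, F., Durot, C. and Jankowski, H. (2019). Least squares estimation in the monotone single index model. {\em Bernoulli} 25.
\bibitem{BG} Balabdaoui, F. and Groeneboom, P. (2021). Profile least squares estimators in the monotone single index model. In {\em Advances in Contemporary Statistics and Econometrics}. Springer.
\bibitem{BC} Baraud, Y. and Chen, J. (2020). Robust estimation of a regression function in exponential families. arXiv preprint.
\bibitem{Bo} Bousquet, O. (2002). A Bennett concentration inequality and its application to suprema of empirical processes. {\em C. R. Math. Acad. Sci. Paris} 334.
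\bibitem{CCK} Chernozhukov, V., Chetverikov, D. and Kato, K. (2015). Comparison and anti-concentration bounds for maxima of Gaussian random vectors. {\em Probab. Theory Related Fields} 162.
\bibitem{Co} Cosslett, S. R. (1983). Distribution-free maximum likelihood estimator of the binary choice model. {\em Econometrica} 51.
\bibitem{Du} Durot, C. (2007). On the $\mathbb L_p$-error of monotonicity constrained estimators. {\em Ann. Statist.} 35.
\bibitem{Gr} Groeneboom, P. (1985). Estimating a monotone density. In {\em Proceedings of the Berkeley Conference in Honor of Jerzy Neyman and Jack Kiefer}, Vol.~II. Wadsworth.
\bibitem{GH} Groeneboom, P. and Hendrickx, K. (2018). Current status linear regression. {\em Ann. Statist.} 46.
\bibitem{JMZ} Jordan, A. I., M\"uhlemann, A. and Ziegel, J. F. (2022). Characterizing the optimal solutions to the isotonic regression problem for identifiable functionals. {\em Ann. Inst. Statist. Math.} 74.
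\bibitem{KP} Kim, J. and Pollard, D. (1990). Cube root asymptotics. {\em Ann. Statist.} 18.
\bibitem{KS} Klein, R. W. and Spady, R. H. (1993). An efficient semiparametric estimator for binary response models. {\em Econometrica} 61.
\bibitem{Ma} Manski, C. F. (1975). Maximum score estimation of the stochastic utility model of choice. {\em J. Econometrics} 3.
\bibitem{MVW} Murphy, S. A., van der Vaart, A. W. and Wellner, J. A. (1999). Current status regression. {\em Math. Methods Statist.} 8.
\bibitem{Po} Portier, F. (2026). A uniform relative deviation inequality for VC-subgraph classes. arXiv:2607.11719.
\bibitem{RWD} Robertson, T., Wright, F. T. and Dykstra, R. L. (1988). {\em Order Restricted Statistical Inference}. Wiley.
\bibitem{Ro} R\"ollin, A. (2013). Stein's method in high dimensions with applications. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 49.
\bibitem{Ta} Tanaka, H. (2008). Semiparametric least squares estimation of monotone single index models and its application to the iterative least squares estimation of binary choice models. Technical report.
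\end{thebibliography}
\end{document}
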